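# The helical XY-model at positive temperature: emergence of Villain's chiral spin liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gibbs measures of the helical XY-model on $\mathbb Z^d$, $d\ge2$, formed by frustrated chains of $\mathbb S^1$-valued spins with a weak interchain coupling $\varepsilon$. In 1978 Villain predicted that such a system has a phase in which the chirality is ordered while the spins are not. We prove this prediction. Let $\sigma$ be the energy of a chirality transition in one chain. We show that chiral order sets in at the temperature $(1+o(1))\,\sigma/(2|\log\varepsilon|)$, and that spin correlations decay exponentially down to temperatures of order $\sqrt\varepsilon$. On the square lattice we find the asymptotics of the chiral transition line with its exact constant. For $d\geq4$ we also prove that magnetic order appears at a temperature of order $\sqrt\varepsilon$.

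## 1. Introduction

Competing interactions can force the spins of a magnet to wind along a helix. For planar spins the helix is either right- or left-handed, so the ground states break a discrete symmetry in addition to the rotational one. A basic question about the phase diagram is whether this handedness, or chirality, can order when the spins do not. We answer it for the helical XY-model with weakly coupled chains.

The energy of a configuration $u:x\in\mathbb Z^d\mapsto u^x\in\mathbb S^1$ is
$$
E(u)=-\sum_{x}\Big(\alpha\,(u^x,u^{x+e_1})-(u^x,u^{x+2e_1})+\varepsilon\sum_{k=2}^d(u^x,u^{x+e_k})\Big),\tag{1.1}
$$
with $\varepsilon\ge0$ and $\alpha=4\cos q$, $0<q<\pi/2$. In a ground state the spins turn by the constant angle $q$ or $-q$ along the chains, that is, in the direction $e_1$.

Chirality transitions have been analyzed rigorously by variational methods. Cicalese and Solombrino [CS] computed by $\Gamma$-convergence the energy of a transition in one chain near the Landau–Lifschitz point $\alpha=4$ (see [CFO] for a two-dimensional extension). For $\mathbb S^2$-valued spins this cost disappears [CRuS]. Cicalese, Reggiani and Solombrino [CReS] interpolate between the two target spaces, and point to the phase diagram of these systems as an open problem. All these results concern configurations of low energy and do not include thermal fluctuations.

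At positive temperature $T=1/\beta$, Villain [V] observed that the chirality of a chain is correlated over a length exponential in $\beta$, whereas the spins are correlated over a length of order $\beta$. Treating the interchain coupling in mean field, he conjectured that a *chiral spin liquid* lies between the paramagnetic and the helical phase. The conjecture is supported by experiments on molecular chains [C+] and by simulations [CCR, SS]. For related models the existence of this phase and the sequence of the transitions have been debated [GD, ON, OK, SPN].

To our knowledge no proof has been given. The closest rigorous results [Sh, BCK] break a discrete symmetry in two-dimensional models with a continuous symmetry, where the magnetization vanishes by the Mermin–Wagner theorem. The usual tools are missing for (1.1): it is neither ferromagnetic nor reflection positive along the chains. Moreover, in Villain's regime the force that aligns the chiralities of different chains is produced only by fluctuations.

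We show that the chiral transition is governed by one parameter $\rho$, the ratio between this induced coupling and the density of chirality transitions in a free chain. For large $\rho$ and $\varepsilon\beta^2$ small, the system is a chiral spin liquid (Theorem 3.2). Below the critical point of the quantum Ising model on $\mathbb Z^{d-1}$ it is paramagnetic (Theorem 3.3). For $d=2$ both thresholds equal $\rho=1$. In every dimension, the transition energy studied in [CS] determines the critical temperature to leading order (Corollary 3.4). We prove magnetic order at lower temperatures only for $d\ge4$, and we do not study the order of the transitions.

The proof starts by attaching to each chain a hidden two-state Markov chain, in the spirit of [RP], that records its chirality. Conditionally on these variables the spins are at high temperature on the length scale $\beta$, so they can be integrated out as in [HK]. The degeneracy of the chiralities is lifted at second order, a mechanism familiar from quantum lattice systems [DFFR]. The outcome is a non-ferromagnetic perturbation of the space-time Ising model. To order it we use reflection positivity across the chains. Along the chains we replace reflection positivity by reversibility and an approximate Markov property.

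## 2. Notation and preliminaries

Constants $c,C>0$ depend only on $d$, $\alpha$ and the parameters fixed in the statement at hand. The parameter $\beta$ is assumed large, and $o(1)$ refers to $\beta\to\infty$ unless stated otherwise. Distances are taken in the sup-norm. Gibbs measures are those of $\beta E$ in the DLR sense.

We write $x=(j,y)\in\mathbb Z\times\mathbb Z^{d-1}$, $u^x=e^{i\theta^x}$ and $\varphi^x=\theta^{x+e_1}-\theta^x\in(-\pi,\pi]$. The *chirality* is $w^x=u^x\times u^{x+e_1}=\sin\varphi^x$. Up to a constant, the energy of one chain is
$$
\tfrac12\sum_j|u^j-2\cos q\,u^{j+1}+u^{j+2}|^2=\sum_jV(\varphi^j,\varphi^{j+1}),
$$
where $V(a,a')=\tfrac12(\cos a+\cos a'-2\cos q)^2+\tfrac12(\sin a-\sin a')^2$. The *energy of a chirality transition* is
$$
\sigma=\inf\Big\{\sum_{j=0}^{n-1}V(a_j,a_{j+1}):\ n\geq1,\ a_0=-q,\ a_n=q\Big\}>0 .
$$
Let $\lambda_0>\lambda_1$ be the two largest eigenvalues of the operator $\mathcal T$ on $L^2(-\pi,\pi)$ with kernel $e^{-\beta V}$. The *chiral correlation length* $\xi=\xi(\beta)$ of a chain is defined by $e^{-1/\xi}=\lambda_1/\lambda_0$.

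We now recall the *space-time Ising model* on $\mathbb R\times\mathbb Z^{d-1}$ with coupling $J$ and rate $h$. It is obtained from independent $\pm1$-valued processes $\chi_y$, each flipping at rate $h$, by the weight $\exp(J\sum_{y\sim y'}\int\chi_y\chi_{y'})$. It represents the ground state of the quantum Ising model. We denote by $\rho_c(d)\in(0,\infty)$ the critical value of $J/h$.

**Theorem 2.1** ([BG]). *One has $\rho_c(2)=1$. If $J/h<\rho_c(d)$, the magnetization at the center of a box of radius $r$ with plus boundary conditions is at most $Ce^{-cr}$.*

In [BG, Theorem 1.1], whose coupling is $\lambda=2J$, the decay is stated for the two-point function. The form above follows from the Simon–Lieb inequality [L] on a time discretization. Indeed, that inequality bounds the magnetization by the sum of the two-point function over the ends of the lines, plus $J$ times its integral over the lateral boundary.

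**Theorem 2.2** ([DSS]). *Consider a ferromagnetic Ising model on a finite graph with an arbitrary external field. The difference between the magnetizations at a site, given plus and given minus spins on a set $D$, is largest when the field vanishes.*

We use the cluster expansion [KP] in the following form. Suppose that *factors* are attached to subsets of the lattice of bounded diameter, boundedly many at each site. A *polymer* is a connected finite family of factors. There is $\eta_0>0$ such that, if every polymer with $k$ factors has activity of modulus at most $\eta_0^k$, then the logarithm of the partition function is $\sum_A\Phi_A$. Here $\Phi_A$ is a power series without constant term in the activities of the polymers contained in $A$, and
$$
\sum_{A\ni v}e^{\operatorname{diam}A}\sup|\Phi_A|\le1\quad\text{for every site }v,\tag{2.1}
$$
the supremum being over all such activities.

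Finally, let $\mu_N$ be the Gibbs measure of (1.1) on the cylinder $\mathbb Z\times(\mathbb Z/N\mathbb Z)^{d-1}$, with $N\geq4$ even. It is unique, since the system is one-dimensional. Regard each chain, together with any variables sampled from it, as a single spin. Then $\mu_N$ is a limit of nearest-neighbor ferromagnets on the torus, so it is reflection positive in the hyperplanes between chains.

Hence the *chessboard estimate* [FILS] holds. Divide the cylinder into $n_c$ congruent columns with cubic cross-section, an even number in each direction. If the event $E_k$ depends on the $k$-th column and is invariant under its reflections, then
$$
\mu_N\Big(\bigcap_kE_k\Big)\le\prod_k\mu_N(\text{the translate of $E_k$ occurs in every column})^{1/n_c}.\tag{2.2}
$$

## 3. Main results

The first statement links the variational problem to the chain at positive temperature.

**Proposition 3.1.** $\ \beta^{-1}\log\xi(\beta)\to\sigma$ *as $\beta\to\infty$.*

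Chirality transitions have density $1/(2\xi)$ in a free chain. We shall see that fluctuations couple the chiralities of adjacent chains with strength $\beta^3\varepsilon^2\sin^2q$ per site. We therefore set
$$
\rho=2\sin^2\!q\;\beta^3\varepsilon^2\,\xi(\beta).
$$

**Theorem 3.2** (Chiral spin liquid). *Let $d\ge2$ and $0<\alpha<4$. There is $\rho_+(d)<\infty$, with $\rho_+(2)=1$, such that for every $\rho_1>\rho_+(d)$ there are $\beta_0,c,C>0$ with the following property. If $\beta\ge\beta_0$, $\rho\ge\rho_1$ and $\varepsilon\beta^2\le c$, then:*

*(i) every Gibbs measure $\mu$ is rotation invariant and satisfies*
$$
\big|\mu\big((u^{j,y},u^{j',y'})\big)\big|\le C\exp\Big(-c\,\frac{|j-j'|}{\beta}-c\,|y-y'|\Big);
$$

*(ii) there are translation invariant Gibbs measures $\mu^\pm$ with $\mu^+(w^x)=-\mu^-(w^x)\ge c$.*

We call the system *paramagnetic* if it has a unique Gibbs measure, and the covariances of translates of bounded local observables decay exponentially in the distance.

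**Theorem 3.3** (Paramagnet). *Let $d\geq2$ and $0<\alpha<4$. For every $\rho_1<\rho_c(d)$ there is $\beta_0$ such that the system is paramagnetic whenever $\beta\ge\beta_0$ and $\rho\le\rho_1$.*

On $\mathbb Z^2$ the two theorems match. They locate the chiral transition at
$$
\varepsilon=\frac{1+o(1)}{\sin q\,\sqrt{2\beta^3\,\xi(\beta)}} .
$$
For $d\geq 3$ they locate it up to a constant factor. In terms of the temperature, the conclusion is sharp in all dimensions.

**Corollary 3.4.** *Let $d\geq2$, $0<\alpha<4$ and $0<\eta<1$, and put $T_\varepsilon=\sigma/(2|\log\varepsilon|)$. For $\varepsilon$ small, the system is paramagnetic for all $T\ge(1+\eta)T_\varepsilon$, and (i) and (ii) of Theorem 3.2 hold for all*
$$C\sqrt\varepsilon\le T\le(1-\eta)T_\varepsilon .$$

*Proof.* By Proposition 3.1, $\rho=\varepsilon^2e^{\beta(\sigma+o(1))}$. So for $\beta\ge\beta_0(\eta)$ the claims follow from the two theorems. For $\beta\le\beta_0$ the Markov chain $(\theta^j,\varphi^j)$ satisfies Doeblin's condition uniformly, so its transition density over a fixed large number of steps is close to $1$. For small $\varepsilon$ the expansion in the proof of Proposition 5.1 then converges without auxiliary variables, and the system is paramagnetic. ∎

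For $d\geq4$ the scale $\sqrt\varepsilon$ is optimal, so the system orders in two steps.

**Proposition 3.5.** *Let $d\ge4$ and $0<\alpha<4$. There are $\beta_0,C_1$ such that, for $\beta\ge\beta_0$ and $\varepsilon\beta^2\ge C_1$, some Gibbs measure satisfies $\mu((u^0,u^x))\not\to0$ as $|x|\to\infty$.*

**Remark 3.6.** For $\alpha=4(1-\delta)$ and $\delta\to0$, the $\Gamma$-limit of [CS] gives $\sigma\sim\frac83\sqrt2\,\delta^{3/2}$. Thus the constant $8/3$ of [CS, CReS] fixes the critical temperature near the Landau–Lifschitz point. For $\mathbb S^2$-valued spins on $\mathbb Z^2$, statement (ii) fails at every temperature by the Mermin–Wagner theorem.

## 4. A single chain at low temperature

The function $V$ vanishes only at $\pm(q,q)$. Its quadratic part there is
$$V_0(x,x')=\tfrac12\sin^2\!q\,(x+x')^2+\tfrac12\cos^2\!q\,(x-x')^2.$$
Hence
$$
V(a,a')\ge c\min_\pm\big(|a\mp q|^2+|a'\mp q|^2\big).\tag{4.1}
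$$
Let $I_+=(0,\pi)$ and $I_-=(-\pi,0)$. Let $\mathcal T_\pm$ be the compression of $\mathcal T$ to $L^2(I_\pm)$, and let $\lambda_+$ and $\psi>0$ be the top eigenvalue and normalized eigenfunction of $\mathcal T_+$.

In the variable $x=\sqrt\beta(a-q)$, the kernel of $\sqrt\beta\,\mathcal T_+$ is at most $e^{-c(x^2+x'^2)}$ and tends to $e^{-V_0}$. So it converges in Hilbert–Schmidt norm. The limit has a simple, strictly dominant eigenvalue with a Gaussian eigenfunction. It follows that:

- $\lambda_+\asymp\beta^{-1/2}$;
- the operator $P=\mathcal T_+/\lambda_+$ has norm at most $1-c$ on $\psi^\perp$;
- the law of $x$ under $\psi^2da$ converges in total variation to a nondegenerate Gaussian.

By (4.1), $\|\mathcal T-\mathcal T_+\oplus\mathcal T_-\|\le e^{-c\beta}$. Treating even and odd functions separately, we find $\lambda_0,\lambda_1=\lambda_+(1+O(e^{-c\beta}))$. The eigenfunctions $\psi_0,\psi_1$ are even and odd, and lie within $e^{-c\beta}$ of $(\psi(a)\pm\psi(-a))/\sqrt2$ in $L^2$. All other eigenvalues have modulus at most $(1-c)\lambda_0$.

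Let $\mathbb P$ be the Gibbs measure of one chain. Under $\mathbb P$, the angle $\theta^0$ is uniform and independent of $(\varphi^j)$, which is a reversible Markov chain with stationary law $\nu=\psi_0^2\,da$. Put $f=\psi_1/\psi_0$. For $n\ge2$ the $n$-step transition density with respect to $\nu$ satisfies
$$
e^{-C_0\beta}\le p_n\le e^{C_0\beta},\qquad p_n(a,a')=1+e^{-n/\xi}f(a)f(a')+r_n(a,a'),\qquad|r_n|\le e^{C_0\beta-cn}.\tag{4.2}
$$
The first bounds hold for $p_1$ because $V$ is bounded, and pass to $p_n$ by averaging. The rest is the spectral decomposition, in which $r_n$ is orthogonal to $1$ and $f$ in each variable. Note also that $\varphi$ changes sign at a given step with probability at most $e^{-c\beta}$.

We work with blocks of length $L=\lceil M\beta\rceil$, where $M$ is a large constant. We require $|r_n|\le e^{-(2C_0+\sigma+1)\beta}$ for $n\geq L$. Put $F=e^{-L/2\xi}f$. Since $p_L(a,-a)=1-F(a)^2+r_L(a,-a)$, we get
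$$
1-|F|\ge\tfrac14e^{-C_0\beta}.\tag{4.3}
$$

*Proof of Proposition 3.1.* For small $\delta>0$ let $B_\pm=\{|a\mp q|<\delta\}$ and $B'_\pm=B_\pm\cap\{\pm f\ge\frac12\}$. All four sets have $\nu$-measure $\frac12+o(1)$.

Fix a path of $n$ steps from $-q$ to $q$ with energy below $\sigma+\eta$. Take $\delta$ so small that the same bound holds for all $\delta$-close paths. Since $\psi_0\le C\sqrt\beta$, we have $\int_{B'_\pm}\psi_0\ge c\beta^{-1/2}$. Therefore
$$
2(1-e^{-n/\xi})=\mathbb E\big(f(\varphi^n)-f(\varphi^0)\big)^2\ge\mathbb P(\varphi^0\in B'_-,\varphi^n\in B'_+)\ge e^{-\beta(\sigma+\eta+o(1))}.
$$
This gives $\limsup\beta^{-1}\log\xi\le\sigma$.

Conversely, (4.2) and $|F|\le1$ give $p_{2L}\ge1-e^{-L/\xi}-e^{-\beta\sigma}$. A path from $B_-$ to $B_+$ contains a piece, of $k$ steps say, that joins the two sets and avoids both in between. The energy of this piece is at least $\max\{\sigma-C\delta^2,c\delta^2(k-1)\}$. Hence
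$$
\tfrac15\big(1-e^{-L/\xi}-e^{-\beta\sigma}\big)\le\mathbb P(\varphi^0\in B_-,\varphi^{2L}\in B_+)\le2L\sum_{k\ge1}(C\sqrt\beta)^ke^{-\beta\max\{\sigma-C\delta^2,\,c\delta^2(k-1)\}} .
$$
The right-hand side is at most $e^{-\beta(\sigma-C\delta^2-o(1))}$, and $\delta$ is arbitrary. ∎

The next lemma says that the phase is lost across one block, even when the block is forced to contain a chirality transition.

**Lemma 4.1.** *Let $D(a,a';\cdot)$ be the density of $\theta^L-\theta^0$, given $\varphi^0=a$ and $\varphi^L=a'$, with respect to the uniform law on the circle. For every $\eta>0$, if $M$ and then $\beta$ are large, $|D-1|\le\eta$ everywhere.*

*Proof.* For $m\in\mathbb Z\setminus\{0\}$ let $U$ be multiplication by $e^{ima}$, and put $\omega_m=\min\{m^2/\beta,1\}$. The constants in this proof do not depend on $M$.

**Step 1:** Let $\Pi$ be the projection on $\psi^\perp$. By the convergence to a Gaussian,
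$$
\|\Pi U\psi\|^2=\iint\big(1-\cos m(a-a')\big)\psi(a)^2\psi(a')^2\,da\,da'\ge c\,\omega_m .
$$
For $m^2\le\beta$ one restricts the integral to $|x|,|x'|\le1$. For $m^2>\beta$ one uses the uniform convergence of the characteristic functions. For a unit vector $v$ we have
$$
1-\|PUPv\|^2\ge c\big(\|\Pi v\|^2+\|\Pi UPv\|^2\big),\qquad\|\Pi UPv\|\ge|\langle\psi,v\rangle|\,\|\Pi U\psi\|-\|\Pi v\| .
$$
Hence $\|PUP\|\le e^{-c\omega_m}$, and so $\|(PU)^n\|\le Ce^{-cn\omega_m}$.

**Step 2:** As in (4.2), there is $k\le C\beta$ such that $\frac12\le P^n(a,a')/(\psi(a)\psi(a'))\le2$ for all $n\ge k$. Let $n\ge4k$. We bound the first and the last $k$ steps pointwise by $P^k$, and the middle part by Step 1. This gives
$$
\big|\big((PU)^{n-1}P\big)(a,a')\big|\le Ce^{-cn\omega_m}\psi(a)\psi(a')\le Ce^{-cn\omega_m}P^n(a,a').\tag{4.4}
$$

**Step 3:** Each prescribed change of sign of $\varphi$ costs a factor $e^{-c\beta}$ in operator norm. Given $\varphi^0$ and $\varphi^L$, the probability of at least $N_0$ changes is thus at most $e^{C\beta}(Le^{-c\beta})^{N_0}$. This is below $e^{-\beta}$ for a suitable constant $N_0$.

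If there are fewer changes, the sign is constant on a stretch of at least $L/N_0-1$ steps. We condition on all the signs and on the values of $\varphi$ outside the interior of the first such stretch. Then (4.4) yields
$$
\big|\mathbb E[e^{im(\theta^L-\theta^0)}\mid\varphi^0,\varphi^L]\big|\le Ce^{-cL\omega_m}+e^{-\beta}.
$$
Two integrations by parts in $\varphi^1$ bound the same quantity by $C\beta^2/m^2$. We use the first bound for $|m|\le\beta^3$ and the second otherwise. Summing the Fourier series gives $|D-1|\le Ce^{-cM}+o(1)$. ∎

**Lemma 4.2.** *There is $q_\beta\to q$ such that, for every $R$ and uniformly in $0\le n\le R\beta$,*
$$
\mathbb E[e^{i(\theta^n-\theta^0)}\mid\varphi^0\in I_\pm]=\exp\Big(\pm iq_\beta n-\frac{n}{8\beta\sin^2q}\Big)+o(1).
$$

*Proof.* By symmetry we consider the sign $+$. The left-hand side is $\langle\psi,(Pe^{ia})^n\psi\rangle+o(1)$. Put $q_\beta=\int a\,\psi^2da$ and $Y=\sqrt\beta(a-q_\beta)$. The Gaussian bound on the kernel of $P$ gives $|q_\beta-q|\le C\beta^{-1/2}$ and $\|PY^k\|\le C$ for $k\le4$. Perturbation theory for a simple isolated eigenvalue then gives, for small real $z$ and uniformly in $\beta$ and $n$,
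$$
\langle\psi,(Pe^{izY})^n\psi\rangle=\big(1-\tfrac12v_\beta z^2+O(z^3)\big)^n+O(z),\qquad v_\beta=\sum_{k\in\mathbb Z}\langle Y\psi,P^{|k|}Y\psi\rangle .
$$
By the spectral gap, $v_\beta$ converges to the sum of the covariances of the Gaussian sequence with energy $\sum_j V_0(x_j,x_{j+1})$. That sum is $1/(2V_0(1,1))=1/(4\sin^2q)$. We conclude by taking $z=\beta^{-1/2}$. ∎

We fix $\eta=\min\{\eta_0/2,e^{-1}\}$, where $\eta_0$ is the constant of the cluster expansion for the factors used in Section 5. We then fix $M$ as in Lemma 4.1.

We can now define the hidden chirality. Block $b$ consists of the sites $bL\le j<(b+1)L$. Put $a_b=\varphi^{bL}$ and $X_b=(\theta^{bL},a_b)$. Given the spins, let $\chi_b\in\{\pm1\}$ be independent, with $\chi_b=s$ having probability
$$
\frac{(1+sF(a_b))(1+sF(a_{b+1}))+r_L(a_b,a_{b+1})}{2p_L(a_b,a_{b+1})}.\tag{4.5}
$$
These two numbers add up to $1$ by (4.2), and are positive by (4.3). Define probability measures and weights by
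$$
\nu_b^\chi=\frac{d\theta}{2\pi}\otimes\frac{(1+\chi_{b-1}F)(1+\chi_bF)}{1+e^{-L/\xi}\chi_{b-1}\chi_b}\,\nu,
$$
$$
g_b^\chi(X_b,X_{b+1})=\Big(1+\frac{r_L(a_b,a_{b+1})}{(1+\chi_bF(a_b))(1+\chi_bF(a_{b+1}))}\Big)D\big(a_b,a_{b+1};\theta^{(b+1)L}-\theta^{bL}\big).
$$

**Lemma 4.3.** *The following hold.*

*(a) One has $|g^\chi_b-1|\le2\eta$ and $\int g_b^\chi\,d\nu_b^\chi=\int g_b^\chi\,d\nu_{b+1}^\chi=1$.*

*(b) Under $\mathbb P$, $\chi$ is the stationary Markov chain with transition probabilities $\frac12(1+e^{-L/\xi}ss')$.*

*(c) Given $\chi$, the vector $(X_{b_1},\dots,X_{b_2})$ has law $\prod_{b_1\le b<b_2}g_b^\chi\prod_{b_1\le b\le b_2}\nu_b^\chi$. Given also $X$, the remaining spins of different blocks are independent, and their law in block $b$ depends only on $X_b,X_{b+1}$.*

*(d) With probability $1-o(1)$, $\varphi^j\in I_{\chi_b}$ for all $bL\le j\le(b+1)L$.*

*Proof.* Statement (a) follows from Lemma 4.1, (4.3) and the orthogonality of $r_L$ to $1$ and $F$.

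The transition density of $X$, multiplied by (4.5), equals $\frac12(1+\chi_bF(a_b))(1+\chi_bF(a_{b+1}))\,g_b^\chi$. Multiply these expressions over an interval of blocks and integrate out the two extreme variables $X$. The result is the weight of the Markov chain in (b) times $\prod g_b^\chi\prod\nu_b^\chi$. By (a), the latter measures are consistent probability measures. This proves (b) and the first part of (c). The second part is the Markov property of the chain.

Finally, (d) holds because $F\to\pm1$ in $\nu$-measure on $I_\pm$, and a change of sign in the block has probability at most $Le^{-c\beta}$. ∎

## 5. The effective energy of the chirality

We return to (1.1) and sample the variables (4.5) in every chain. Blocks are labelled by $v=(b,y)$, and distances are measured in these labels. From now on $\mathbb P$ is the product measure over the chains. For a transverse edge $e=\{(b,y),(b,y')\}$ set
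$$
W_e=\frac1L\sum_{bL\le j<(b+1)L}\cos(\theta^{j,y}-\theta^{j,y'}),\qquad t=\beta\varepsilon L\le(M+1)\varepsilon\beta^2 .
$$
The interchain Boltzmann factor is $\exp(t\sum_eW_e)$.

We write $e\parallel e'$ if the two edges join the same pair of chains, at positions $b\le b'$ say. In that case put $G_{e,e'}(\chi)=\mathbb E[W_eW_{e'}\mid\chi]$. By Lemma 4.3(c), this depends only on the values of $\chi$ in the two chains at positions $b-1,\dots,b'+1$. By rotation invariance,
$$
G_{e,e'}=\frac1{2L^2}\sum_{j,j'}\operatorname{Re}\Big(\mathbb E[e^{i(\theta^{j',y}-\theta^{j,y})}\mid\chi]\;\mathbb E[e^{-i(\theta^{j',y'}-\theta^{j,y'})}\mid\chi]\Big),\tag{5.1}
$$
where $j$ and $j'$ run over blocks $b$ and $b'$. Given $\chi$ and all the $a_b$, the phase increments in different blocks are independent. By Lemma 4.1, each block between $b$ and $b'$ contributes a factor of modulus at most $\eta$ to each expectation. Thus
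$$
|G_{e,e'}|\le Ce^{-2|b-b'|}.\tag{5.2}
$$

**Proposition 5.1.** *There is $t_0>0$ such that the following hold for $t\le t_0$, for every Gibbs measure $\mu$ on $\mathbb Z^d$ and, uniformly in $N$, for $\mu=\mu_N$.*

*(a) The law of $\chi$ is a Gibbs measure, relative to the Markov chains of Lemma 4.3(b), with weight $e^H$, where*
$$
H(\chi)=\frac{t^2}2\sum_e\sum_{e'\parallel e}G_{e,e'}(\chi)+\sum_A\Psi_A(\chi|_A),\qquad\sum_{A\ni v}e^{\operatorname{diam}A}\|\Psi_A\|_\infty\le Ct^3,\tag{5.3}
$$
*and $\Psi$ is translation invariant and independent of the choice of Gibbs measure.*

*(b) The law $\mu(\cdot\mid\chi)$ is rotation invariant and independent of the choice of Gibbs measure. Let $O,O'$ be local spin observables bounded by $1$, whose blocks are at distance $r$. Then*
$$|\operatorname{Cov}_\mu(O,O'\mid\chi)|\le Ce^{-r},\qquad|\mu(O\mid\chi)-\mathbb E[O\mid\chi]|\le Ct .$$
*Modifying $\chi$ at distance more than $r$ from the blocks of $O$ changes $\mu(O\mid\chi)$ by at most $Ce^{-r}$. Here $C$ also depends on the diameters of the two sets of blocks.*

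*Proof.* Let $\Lambda$ be a finite box of blocks. We condition on $\chi$ and on all spins except the $X_v$ with $v\in\Lambda$ and the interior spins of the blocks adjacent to these $X_v$. As reference measure we take $\prod_{v\in\Lambda}\nu_v^\chi$, completed by the laws of the interior spins from Lemma 4.3(c). The conditional measure then has density proportional to
$$
\prod_v\big(1+(g_v^\chi-1)\big)\prod_e\big(1+(e^{t_eW_e}-1)\big),\qquad t_e=t .
$$
We attach $g_v^\chi-1$ to $\{v,v+e_1\}$, and $e^{t_eW_e}-1$ to $e\cup(e+e_1)$. Families of factors attached to disjoint sets are independent under the reference measure. Hence the integral $\Xi_\Lambda(\chi)$ of the product is a polymer partition function.

By Lemma 4.3(a), every factor has modulus at most $\eta_0$ for complex $|t_e|\le2t_0$, if $t_0$ is small. So $\log\Xi_\Lambda=\sum_A\Phi_A$, and (2.1) holds uniformly in $\chi$ and in the frozen spins. Each $\Phi_A$ is analytic in the $t_e$ with $e\subset A$. It depends on $\chi$ only within distance one of $A$, and we enlarge $A$ accordingly. It depends on $\Lambda$ and on the frozen spins only if $A$ reaches the boundary of $\Lambda$.

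To prove (b), insert additional factors $e^{zO}-1$ and $e^{z'O'}-1$, differentiate at $z=z'=0$, and let $\Lambda$ increase. Cauchy's estimates and (2.1) give the stated bounds, and show that the limit does not depend on the frozen spins. In particular it is unchanged when they are rotated.

For (a), the computation in Lemma 4.3 shows that the conditional law of $\chi$ in a set well inside $\Lambda$ is proportional to the Markov weight times $\Xi_\Lambda(\chi)$. Letting $\Lambda$ increase, we find that $\chi$ is Gibbs with $H=\sum_A\Phi_A$.

Let $\Psi_A$ be the remainder of the second order Taylor expansion of $\Phi_A$ in $t$. It satisfies (5.3) by Cauchy's estimates. The term of order zero vanishes, since by Lemma 4.3(a) a polymer made only of factors $g_v^\chi-1$ has activity zero.

To identify the other two terms, take only finitely many $t_e$ different from zero. By Lemma 4.3(c) we then have $\sum_A\Phi_A=\log\mathbb E[e^{\sum t_eW_e}\mid\chi]$. Differentiating at zero gives
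$$
\sum_A\partial_{t_e}\Phi_A=\mathbb E[W_e\mid\chi]=0,\qquad\sum_A\partial_{t_e}\partial_{t_{e'}}\Phi_A=\mathbb E[W_eW_{e'}\mid\chi].
$$
Rotating a single chain by $\pi$ shows that the first expectation vanishes, and that the second vanishes unless $e\parallel e'$. Energy differences are absolutely convergent sums, so we may regroup the terms as in (5.3). ∎

We now compute the coupling. For $s,s'\in\{\pm1\}$, let $\Gamma(s,s')$ be the value of $\frac12\sum_{e'\parallel e}G_{e,e'}$ when $\chi\equiv s$ on one chain and $\chi\equiv s'$ on the other. Set
$$
J_*=L\beta^3\varepsilon^2\sin^2q,\qquad\text{so that}\qquad J_*\asymp t^2,\qquad\rho=2\xi J_*/L .
$$

**Lemma 5.2.** *One has $t^2\,\Gamma(s,s')=J_*(1+ss')+o(1)\,t^2$.*

*Proof.* By (5.2) and dominated convergence, it suffices to find the limit of each $G_{e,e'}$. By Lemma 4.3(d), conditioning on $\chi=s$ in finitely many blocks differs by $o(1)$ in total variation from conditioning on $\varphi^j\in I_s$. So Lemma 4.2 applies to (5.1).

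If $s=s'$, the summand is $\exp(-|j-j'|/(4\beta\sin^2q))+o(1)$. Summing gives
$$\Gamma=\frac1{4L}\cdot8\beta\sin^2q+o(1)=\frac{2J_*}{t^2}+o(1).$$
If $s\ne s'$, the exponential is multiplied by $\cos(2q_\beta(j-j'))$. Its sum over $j'$ is then bounded, because $0<2q<\pi$, and so $\Gamma=o(1)$. ∎

Let $e=\{v,v'\}$, and let $\Delta_e$ be the distance from $e$ to the nearest flip of $\chi$ in its two chains. Lemma 5.2 and (5.2) give
$$
\frac{t^2}2\sum_{e'\parallel e}G_{e,e'}(\chi)=J_*(1+\chi_v\chi_{v'})+o(1)\,t^2+O(t^2e^{-\Delta_e}).\tag{5.4}
$$

## 6. Chiral order in the regime $\rho>\rho_+$

We begin with a finite-size estimate for the space-time Ising model. A *cell* is a translate of $[0,\ell]\times\{0,\dots,\ell-1\}^{d-1}$ by a vector of $\ell\mathbb Z^d$. A *cube* is a box of side $2\ell$ made of $2^d$ cells. Cubes are indexed by $\mathbb Z^d$, neighboring cubes share cells, and the cubes split into $2^d$ tilings. A cube is *$\kappa$-good* if the averages of $\chi$ over its cells are all at least $\kappa$, or all at most $-\kappa$.

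By the Peierls argument, for each $\kappa\in(0,1]$ there is $p(\kappa)\in(0,\frac12)$ with the following property. Suppose that every finite set of $k$ cubes is entirely bad with probability at most $(2p(\kappa))^{k/2^d}$. Then any two cubes are joined by a path of good cubes with probability at least $1-\kappa^2/4$.

**Lemma 6.1.** *There is $\rho_+(d)<\infty$, with $\rho_+(2)=1$, such that for every $h_1<1/\rho_+(d)$ there are $\kappa$ and $\ell$ as follows. Consider the model with $J=1$ and $h\le h_1$ on $[0,2\ell k]\times(\mathbb Z/N\mathbb Z)^{d-1}$, with free ends and $N\in4\ell\mathbb N$, tiled by $K$ cubes. The probability that each of them either fails to be $2\kappa$-good or contains more than $\ell^{d+1}$ flips is at most $2^{N^{d-1}}p(\kappa)^K$.*

*Proof.* **The case $d\ge3$.** Take $\kappa=\frac12$. The weight is proportional to $e^{-2\mathcal L}$, where $\mathcal L$ is the total length on which adjacent lines disagree. Under the independent processes its expectation is at least $2^{-N^{d-1}}e^{-h(2\ell)^dK}$. A cube on which $\chi$ is not constant either contains a flip or contributes $2\ell$ to $\mathcal L$. So the probability is at most
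$$
2^{N^{d-1}}\Big[e^{h(2\ell)^d}\big(h(2\ell)^d+e^{-4\ell}\big)\Big]^K .
$$
It suffices to choose $\ell$ large and then $1/\rho_+$ small.

**The case $d=2$.** We use the random-cluster representation, with its monotonicity and planar duality [Bj]. Lines are cut at rate $h$, adjacent lines are joined at rate $2$, each cluster has weight $2$, and clusters receive independent uniform signs.

Whatever the configuration outside a rectangle, the dual configuration inside is dominated by the wired model with coupling $h_1$ and rate $1$. This model is subcritical. By Theorem 2.1 and the FKG inequality, a unit segment is joined by a dual path to distance $r$ with probability at most $Ce^{-cr}$. This holds conditionally on everything at distance more than $r+2$.

It follows that, for large $r$, a point is joined by a primal path to distance $r$ with probability at least some $\vartheta>0$ independent of $r$, conditionally on everything at distance more than $2r$. Indeed, otherwise a dual circuit within distance $r+1$ surrounds the point. Circuits that cross its line at distance more than a large constant $r_0$ have total probability at most $\frac12$. The others are excluded if the line has no cut within distance $r_0$, and the FKG inequality combines the two events.

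Let $R=\lfloor\sqrt\ell\rfloor$ and let $Q$ be a cube. Conditionally on the configuration outside $Q$, each of the following events has probability tending to $1$ as $\ell\to\infty$, uniformly in $h\leq h_1$.

1. No dual path of diameter $R$ contains a point at distance at least $2R$ from $Q^c$.
2. In each cell, the points joined within $Q$ to distance $3R$ have density at least $\vartheta/10$.
3. There are at most $\ell^3$ cuts in $Q$.

The first claim is a union bound. For the second, divide the cell into squares of side $20R$, apply the lower bound $\vartheta$ in their central squares of side $8R$, and use Azuma's inequality. For the third, the cuts are dominated by a Poisson process of rate $2h$.

On the first event, every strip of width $2R$ in the inner part of $Q$ is crossed lengthwise by a primal path. Consider the points at distance at least $6R$ from $Q^c$. Those joined to distance $3R$ meet one of these crossings, so they lie in a single cluster. The others lie in clusters contained in $Q$ and of diameter at most $6R$. The signs of these small clusters contribute to each cell average a centered variable of variance $O(R^2/\ell^2)$, independently for different cubes of the tiling.

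Thus, given the three events, $Q$ is $\vartheta/20$-good with probability tending to $1$, and it contains at most $\ell^3$ flips. Take $\kappa=\vartheta/40$ and $\ell$ large. Conditioning on the cubes one after the other gives the bound $p(\kappa)^K$. ∎

*Proof of Theorem 3.2.* Statement (i) follows from Proposition 5.1(b), since $\mu(u^x\mid\chi)=0$.

To prove (ii), fix $h_1\in(1/\rho_1,1/\rho_+)$, and take $\kappa$, $\ell$ and $p=p(\kappa)$ from Lemma 6.1. In this proof $o(1)$ refers to $\beta\to\infty$ and $t\to0$, uniformly in $N$. We write $C_*$ for constants that may depend on $N,\beta,\varepsilon$.

Put $n=\lceil\ell/J_*\rceil$ and place block $b$ at time $b\ell/n$. By Lemma 4.3(b), under $\mathbb P$ each chain of $\chi$ is the restriction of a process flipping at rate
$$
h=\frac{nL}{2\xi\ell}\le\frac{1+J_*}{\rho}\le h_1 .
$$
We call a cube *bad* if it is not $\kappa$-good, where averages are now taken over the blocks of each cell, both end times included. Fix one tiling of the cylinder. Each of its layers contains $n_c=(N/2\ell)^{d-1}$ cubes. Let $A_k$ be the event that all cubes of the $k$-th layer are bad.

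**Step 1:** We show that
$$
\limsup_{k\to\infty}\mu_N(A_0\cap\dots\cap A_{k-1})^{1/k}\le(3p/2)^{n_c}.\tag{6.1}
$$
Let $K=kn_c$, and let $\mathcal N$ be the number of flips of the continuous-time processes in these $k$ layers. By Proposition 5.1(a), the law of $\chi$ in these layers has, up to a factor $C_*$, the density $e^{H_k}/\mathbb Ee^{H_k}$ with respect to $\mathbb P$. Here $H_k$ collects the terms of (5.3) supported in the layers.

The layers contain $O(K/t^2)$ blocks. We apply (5.3) and (5.4), and replace sums by integrals at a cost $O(t^2)$ per flip. Up to an additive constant, this gives
$$
\Big|H_k-\sum_{y\sim y'}\int\chi_y\chi_{y'}\Big|\le o(1)(K+\mathcal N)+C_* .
$$
Let $\langle\cdot\rangle$ be the measure of Lemma 6.1, and put $A=A_0\cap\dots\cap A_{k-1}$. The density of $\langle\cdot\rangle$ with respect to $\mathbb P$ is at most $e^{CK}$, so $\langle e^{\mathcal N}\rangle\le e^{CK}$. The inequalities of Hölder and Jensen yield
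$$
\mu_N(A)\le C_*e^{o(1)K}\frac{\langle1_Ae^{o(1)\mathcal N}\rangle}{\langle e^{-o(1)\mathcal N}\rangle}\le C_*e^{o(1)K}\langle1_A\rangle^{1-o(1)} .
$$
For large $n$, a $2\kappa$-good cube with at most $\ell^{d+1}$ flips is not bad. So (6.1) follows from Lemma 6.1.

The same comparison gives $\mu_N(e^{\mathcal N})\le C_*e^{CK}$. By Jensen's inequality and $k\to\infty$,
$$
\mu_N(\chi_v\ne\chi_{v+e_1})\le C/n=o(1).\tag{6.2}
$$

**Step 2:** We extend (6.1) to arbitrary sets of layers. Write $\boldsymbol\chi_b=(\chi_{b,y})_y$. This process is stationary under $\mu_N$. It is also reversible. Indeed, the symmetry $\theta^{j,y}\mapsto-\theta^{1-j,y}$ of the energy sends $a_b$ to $a_{-b}$, and (4.5) is symmetric in $a_b,a_{b+1}$.

The terms of (5.3) that involve both a position before $b$ and a position after $b$ have total size at most $Ct^2N^{d-1}$. Deleting them gives the Gibbs measure of a one-dimensional system with exponentially decaying interaction. That measure is unique, so under it the past and the future are independent given $\boldsymbol\chi_b$. Therefore, for nonnegative functions $O_-$ of $(\boldsymbol\chi_{b'})_{b'\le b}$ and $O_+$ of $(\boldsymbol\chi_{b'})_{b'\ge b}$,
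$$
\Theta^{-1}\mu_N\big(O_-\,\mu_N(O_+\mid\boldsymbol\chi_b)\big)\le\mu_N(O_-O_+)\le\Theta\,\mu_N\big(O_-\,\mu_N(O_+\mid\boldsymbol\chi_b)\big),\tag{6.3}
$$
where $\Theta=e^{Ct^2N^{d-1}}=(1+o(1))^{n_c}$.

On the $L^2$ space of the law of $\boldsymbol\chi_0$, define
$$(B\phi)(\boldsymbol\chi_0)=\mu_N\big(1_{A_0}\,\phi(\boldsymbol\chi_{2n})\mid\boldsymbol\chi_0\big).$$
The event $A_0$ is invariant under time reversal, so $B$ is self-adjoint. It is also a matrix with nonnegative entries. Hence $\|B\|=\limsup_k\langle1,B^k1\rangle^{1/k}$. The lower bound in (6.3), together with (6.1), gives $\|B\|\le\Theta(3p/2)^{n_c}$.

Now let $\mathcal K\subset\mathbb Z$ be finite. We apply the upper bound in (6.3) at both ends of each layer in $\mathcal K$. Each of these layers produces the operator $B$. Each gap between them produces a conditional expectation, which has norm $1$ by stationarity. Therefore
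$$
\mu_N\Big(\bigcap_{k\in\mathcal K}A_k\Big)\le\big(\Theta^2\|B\|\big)^{|\mathcal K|}\le(2p)^{n_c|\mathcal K|}.\tag{6.4}
$$

**Step 3:** Consider $k$ cubes of the tiling. We apply (2.2) to the events that the chosen cubes in a given column are bad. The right-hand side consists of events of the form (6.4). So all $k$ cubes are bad with probability at most $(2p)^k$. Any set of $k$ cubes has at least $k/2^d$ members in one tiling, so it is entirely bad with probability at most $(2p)^{k/2^d}$.

Let $\mu$ be a limit point of $\mu_N$ as $N\to\infty$. Its spin marginal is a translation invariant Gibbs measure on $\mathbb Z^d$. Neighboring good cubes have the same sign. By the choice of $p$, the product of the averages of $\chi$ over any two cells therefore has expectation at least $\kappa^2(1-\kappa^2/4)-\kappa^2/4\ge\kappa^2/2$.

The spatial averages $\bar\chi$ and $\bar w$ exist by the ergodic theorem, and we obtain
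$$\mu(|\bar\chi|)\ge\mu(\bar\chi^2)\ge\kappa^2/2-o(1).$$

**Step 4:** Let $x$ be a site of block $v$. If $\chi$ is constant on $v-e_1,v,v+e_1$, then Lemma 4.3(c),(d) and Proposition 5.1(b) give
$$\mu\big(|w^x-\chi_v\sin q|\;\big|\;\chi\big)=o(1).$$
By (6.2), it follows that $\mu(|\bar w-\bar\chi\sin q|)=o(1)$. Thus $|\bar w|\ge\frac14\kappa^2\sin q$ with positive probability.

Since $\mu$ is invariant under $\theta\mapsto-\theta$, both events $\{\pm\bar w\ge\frac14\kappa^2\sin q\}$ have positive probability. They are translation invariant tail events, so conditioning on them gives the Gibbs measures $\mu^\pm$. ∎

## 7. Uniqueness in the regime $\rho<\rho_c$

*Proof of Theorem 3.3.* Fix $\rho_2\in(\rho_1,\rho_c)$. Put $n=\lceil2\xi/L\rceil$, which tends to infinity, and place block $b$ at time $b/n$. The flip rate then tends to $1$. Moreover $nJ_*\le\rho_2$, so $nt^2\le C$ and $t\to0$.

We group the blocks of each chain into *segments* of $n$ consecutive blocks, and identify the set of segments with $\mathbb Z^d$. We verify the criterion of Dobrushin and Shlosman [DS] for $\chi$ in the box of segments $\Lambda=\{1,\dots,\ell\}^d$.

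Let $S\notin\Lambda$ be a segment, and consider two boundary conditions that differ only on $S$. Couple the corresponding laws in $\Lambda$ so as to minimize the expected number of segments where they differ. Let $\gamma_S$ be the supremum of this minimum over all such pairs. We claim that, for $\ell$ and then $\beta$ large,
$$
\sum_{S\notin\Lambda}\gamma_S\,e^{\operatorname{dist}(S,\Lambda)/2}\le|\Lambda|/4 .\tag{7.1}
$$
Below, $o(1)$ refers to $\beta\to\infty$ at fixed $\ell$, uniformly in the boundary conditions.

**Step 1:** Let $r=\operatorname{dist}(S,\Lambda)\ge2$. A term $G_{e,e'}$ involving both $S$ and $\Lambda$ spans at least $n(r-1)$ blocks. By (5.2) and (5.3), the terms of $H$ involving both have total size at most $C\ell^dn(t^2e^{-n(r-1)}+t^3e^{-r})$. So $\gamma_S\le o(1)e^{-r}$, and these segments contribute $o(1)$ to (7.1).

**Step 2:** We approximate the law in $\Lambda$, with boundary condition $\zeta$, by an Ising model. For edges inside $\Lambda$ we use (5.4). Now let $e$ join a block $v$ of $\Lambda$ to a chain outside. In $\frac{t^2}2\sum_{e'}G_{e,e'}$ we keep the terms with $|b-b'|\le n/2$, and we replace $\chi$ on the inner chain by the constant $\chi_v$. The result is an affine function of $\chi_v$, that is, an external field. This field is $O(t^2)$ and depends on $\zeta$ only in segments at distance one. We drop all remaining terms.

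Let $\pi^\zeta$ be the resulting measure. It is a ferromagnetic Ising model on the blocks of $\Lambda$, with the Markov weights along the chains, coupling $J_*$ across them, and an external field.

Up to a constant, the error in the energy is $o(1)(1+\mathcal N)$, where $\mathcal N$ counts the flips in $\Lambda$. Both energies are bounded by $C\ell^d$, and $\mathcal N$ is tight under the Markov chains with any prescribed endpoints. Hence $\pi^\zeta$ is within $o(1)$ of the true law in total variation.

**Step 3:** Let $\operatorname{dist}(S,\Lambda)=1$, and let $\zeta,\zeta'$ differ only on $S$. The fields of $\pi^\zeta$ and $\pi^{\zeta'}$ differ only on the set $D$ of blocks in segments adjacent to $S$. Conditioning either measure on $\chi=\pm1$ on $D$ therefore gives the same measures $\pi^\pm$. Both $\pi^\zeta$ and $\pi^{\zeta'}$ lie stochastically between $\pi^-$ and $\pi^+$.

Put $r=\lceil\log^2\ell\rceil$, and let $\Lambda'$ be the part of $\Lambda$ within distance $r$ of $S$. Let $v$ be a block of $\Lambda'$ adjacent to $\Lambda\setminus\Lambda'$. By Theorem 2.2 and Griffiths' inequalities, $\pi^+(\chi_v)-\pi^-(\chi_v)$ is at most twice the magnetization at the center of a box of radius $r-3$, with plus boundary conditions, no field and transverse coupling $\rho_2/n$. As $n\to\infty$ this discrete model converges to the space-time model. So Theorem 2.1 bounds the difference by $Ce^{-cr}+o(1)$.

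Couple $\pi^\zeta$ and $\pi^+$ monotonically. There are $O(r^{d-1})$ blocks $v$ that neighbor $\Lambda\setminus\Lambda'$ along a chain, and $O(nr^{d-1})$ that neighbor it transversally. If the two configurations agree on the former, the conditional laws in $\Lambda\setminus\Lambda'$ differ in total variation by at most $CJ_*$ times the number of disagreements on the latter.

Since $nJ_*\le\rho_2$, the marginals of $\pi^\zeta$ and $\pi^+$ on $\Lambda\setminus\Lambda'$ are within $Cr^{d-1}e^{-cr}+o(1)$ of each other. The same holds for $\pi^{\zeta'}$. Therefore
$$
\gamma_S\le(2r+1)^d+C\ell^dr^{d-1}e^{-cr}+o(1)\le C\log^{2d}\ell .
$$
There are $O(\ell^{d-1})$ such segments, so (7.1) follows.

**Step 4:** Since the interaction has infinite range, we recall the argument of [DS]. Let $\Delta_0\subset\Delta$ be finite sets of segments, and put $\omega_S=e^{-\operatorname{dist}(S,\Delta_0)/2\ell}$. Take two boundary conditions outside $\Delta$. Choose a coupling of the corresponding laws that minimizes $\sum_S\omega_Sd_S$, where $d_S$ is the probability of disagreement on $S$.

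Resampling in a translate $\Lambda+z\subset\Delta$ cannot lower this sum. Hence
$$
\sum_{S\in\Lambda+z}\omega_Sd_S\le2\sum_{S\notin\Lambda+z}\gamma_{S-z}\,e^{\operatorname{dist}(S,\Lambda+z)/2}\,\omega_Sd_S .
$$
For the other translates we use $d_S\le1$. Summing over $z$ and applying (7.1), we get
$$
\sum_{S\in\Delta_0}d_S\le\sum_S\omega_Sd_S\le2\sum_{\operatorname{dist}(S,\Delta^c)\le\ell}\omega_S .
$$
Thus the law of $\chi$ is unique. Moreover, functions of $\chi$ in two boxes of radius $r$ at distance $r$ have covariance exponentially small in $r$.

By Proposition 5.1(b), the Gibbs measure of the spins is unique as well. The same statement shows that both terms of
$$
\operatorname{Cov}(O,O')=\mu\big(\operatorname{Cov}(O,O'\mid\chi)\big)+\operatorname{Cov}\big(\mu(O\mid\chi),\mu(O'\mid\chi)\big)
$$
decay exponentially in the distance between $O$ and $O'$. ∎

## 8. Magnetic order in the regime $\varepsilon\beta^2\gg1$

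*Proof of Proposition 3.5.* For a constant $A\geq1$, put $k=\lceil A/(\beta\varepsilon)\rceil$ and
$$Z_y^\pm=\frac1k\sum_{0\le j<k}e^{i(\theta^{j,y}\mp q_\beta j)}.$$
We apply the infrared bound [FSS] to $\mu_N$, with the chains as spins. It states that the Fourier transform of $\mu_N(Z_0^\pm\overline{Z_y^\pm})$ at a momentum $\mathbf p\ne0$ is at most $C/(\beta\varepsilon k|\mathbf p|^2)\le C/(A|\mathbf p|^2)$. This is integrable because $d-1\ge3$. So, for $A$ fixed large enough, every limit point of $\mu_N$ has long-range order provided that
$$
\mu_N\big(|Z_0^+|^2+|Z_0^-|^2\big)\ge\tfrac18 .\tag{8.1}
$$

This is trivial if $k=1$. Otherwise $\beta\varepsilon k\le2A$ and $k\le2A\beta/C_1$. Let $\mathcal E$ be the event that both $|Z_0^\pm|<\frac12$. By Lemma 4.2, $\mathbb P(\mathcal E)\le CA/C_1+o(1)$.

By (4.1), $p_2(a,a)\,\nu(da)\le C\sqrt\beta\,e^{-c\beta(|a|-q)^2}da$. In view of the Gaussian limit of $\nu$, the variables $p_2(\varphi^0,\varphi^0)$ are uniformly integrable as $\beta\to\infty$. By the Cauchy–Schwarz inequality, the operator $\phi\mapsto\mathbb E[1_{\mathcal E}\,\phi(\varphi^k)\mid\varphi^0]$ on $L^2(\nu)$ has squared norm at most $\mathbb E[1_{\mathcal E}\,p_2(\varphi^{k-1},\varphi^{k-1})]$. Given $R$, its norm is therefore at most $e^{-R}$ once $C_1$ and $\beta$ are large.

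Divide the chains into intervals of length $k$. Under $\mathbb P$, the translates of $\mathcal E$ occur in $m$ prescribed intervals with probability at most $e^{-Rm}$. Consider a long piece of the cylinder containing $K$ intervals, and let $\mathcal N$ count the occurrences in it. Then $\mathbb Ee^{R\mathcal N}\le2^K$.

Since $\beta\varepsilon k\le2A$, the density of $\mu_N$ with respect to $\mathbb P$ on this piece is at most $C_*e^{CAK}$, with $C_*$ independent of $K$. Jensen's inequality and $K\to\infty$ give
$$R\,\mu_N(\mathcal E)\le CA+\log2.$$
For $R$ large we get $\mu_N(\mathcal E)\le\frac12$, and (8.1) follows. ∎

## References

[BCK] M. Biskup, L. Chayes, S. A. Kivelson, *Order by disorder, without order, in a two-dimensional spin system with O(2) symmetry*, Ann. Henri Poincaré 5 (2004).

[Bj] J. E. Björnberg, *Graphical representations of Ising and Potts models*, PhD thesis, arXiv:1011.2683.

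[BG] J. E. Björnberg, G. R. Grimmett, *The phase transition of the quantum Ising model is sharp*, J. Stat. Phys. 136 (2009).

[CFO] M. Cicalese, M. Forster, G. Orlando, *Variational analysis of a two-dimensional frustrated spin system: emergence and rigidity of chirality transitions*, SIAM J. Math. Anal. 51 (2019).

[CReS] M. Cicalese, D. Reggiani, F. Solombrino, *From discrete to continuum in the helical XY-model: emergence of chirality transitions in the $S^1$ to $S^2$ limit*, arXiv preprint (2024).

[CRuS] M. Cicalese, M. Ruf, F. Solombrino, *Chirality transitions in frustrated $S^2$-valued spin systems*, Math. Models Methods Appl. Sci. 26 (2016).

[CS] M. Cicalese, F. Solombrino, *Frustrated ferromagnetic spin chains: a variational approach to chirality transitions*, J. Nonlinear Sci. 25 (2015).

[CCR] F. Cinti, A. Cuccoli, A. Rettori, *Vector chiral spin liquid phase in absence of geometrical frustration*, arXiv:1005.1687.

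[C+] F. Cinti et al., *Two-step magnetic ordering in quasi-one-dimensional helimagnets: possible experimental validation of Villain's conjecture about a chiral spin liquid phase*, Phys. Rev. Lett. 100 (2008), 057203.

[DFFR] N. Datta, R. Fernández, J. Fröhlich, L. Rey-Bellet, *Low-temperature phase diagrams of quantum lattice systems II*, Helv. Phys. Acta 69 (1996).

[DSS] J. Ding, J. Song, R. Sun, *A new correlation inequality for Ising models with external fields*, Probab. Theory Related Fields 186 (2023).

[DS] R. L. Dobrushin, S. B. Shlosman, *Constructive criterion for the uniqueness of Gibbs field*, in Statistical Physics and Dynamical Systems, Birkhäuser, 1985.

[FILS] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon, *Phase transitions and reflection positivity I*, Comm. Math. Phys. 62 (1978).

[FSS] J. Fröhlich, B. Simon, T. Spencer, *Infrared bounds, phase transitions and continuous symmetry breaking*, Comm. Math. Phys. 50 (1976).

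[GD] T. Garel, S. Doniach, J. Phys. C 13 (1980), L887.

[HK] K. Haller, T. Kennedy, *Absence of renormalization group pathologies near the critical temperature. Two examples*, J. Stat. Phys. 85 (1996).

[KP] R. Kotecký, D. Preiss, *Cluster expansion for abstract polymer models*, Comm. Math. Phys. 103 (1986).

[L] E. H. Lieb, *A refinement of Simon's correlation inequality*, Comm. Math. Phys. 77 (1980).

[OK] T. Okubo, H. Kawamura, *Phase transition of the three-dimensional chiral Ginzburg–Landau model: search for the chiral phase*, arXiv:1001.4662.

[ON] S. Onoda, N. Nagaosa, Phys. Rev. Lett. 99 (2007), 027206.

[RP] L. C. G. Rogers, J. W. Pitman, *Markov functions*, Ann. Probab. 9 (1981).

[SPN] H. Schenck, V. L. Pokrovsky, T. Nattermann, *Vector chiral phases in the frustrated 2D XY model and quantum spin chains*, Phys. Rev. Lett. 112 (2014), 157201.

[Sh] S. B. Shlosman, *Phase transitions for two-dimensional models with isotropic short-range interactions and continuous symmetries*, Comm. Math. Phys. 71 (1980).

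[SS] A. O. Sorokin, A. V. Syromyatnikov, *Chiral spin liquid in two-dimensional XY helimagnets*, arXiv:1203.2235.

[V] J. Villain, *Chiral order in helimagnets*, Ann. Israel Phys. Soc. 2 (1978), 565.
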